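\documentclass[reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{subsection}

\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}

\newcommand{\CC}{\mathcal{C}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Ql}{\mathbb{Q}_\ell}
\newcommand{\Qlbar}{\overline{\mathbb{Q}}_\ell}
\newcommand{\kbar}{\overline{k}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\DeclareMathOperator{\ord}{ord}
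\DeclareMathOperator{\rk}{Rank}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\en}{End}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ver}{Ver}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title{Rational points on elliptic curves in Artin-Schreier extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Pries and Ulmer showed that a parity condition on the conductor forces the $L$-function of an abelian variety over a global function field of odd characteristic to vanish to high order in Artin-Schreier extensions. We show that for elliptic curves over $k(t)$ almost all of these zeros come from rational points. For every such curve which is tame at infinity, the analytic and Mordell-Weil ranks over the field defined by $u^q\pm u=t$ differ by $O(q^{1-\delta})$ for some $\delta>0$. Nothing is assumed about parity, monodromy, or the finite bad fibers. The result extends to abelian varieties with real multiplication and a place of potentially multiplicative reduction. Over an arbitrary base curve we treat $u^q\pm u=f$ for generic $f$. There we show, for a class of abelian varieties of any dimension, that the bounds of Pries and Ulmer are asymptotically exact, and that for elliptic curves they are attained by rational points.
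\end{abstract}

\maketitle

\section{Introduction}
Let $k$ be a field with $r$ elements and odd characteristic $p$, let $F$ be the function field of a smooth, projective, geometrically irreducible curve $\CC$ over $k$, and let $J$ be an abelian variety over $F$. The rank of $J(F)$ is at most the order of vanishing of $L(J/F,s)$ at $s=1$. The Birch and Swinnerton-Dyer (BSD) conjecture predicts equality, but zeros are much easier to produce than points.

Let $f\in F$ be a non-constant function whose poles have order prime to $p$. For $q=r^\nu$, put
$$K_q^\pm=F[u]/(u^q\pm u-f).$$
The fields $K_q^-$ form the usual Artin-Schreier tower, and $K_q^+\subset K_{q^2}^-$. Suppose that $J$ is tame at the poles of $f$ and that its conductor away from the poles has odd degree. Building on \cite{Ulmer07}, Pries and Ulmer proved \cite[Thm.~2.7.1, Cor.~2.7.3]{PU} that
\begin{equation}\label{eq:PU}
\ord_{s=1}L(J/K_q^+,s)\ge\frac{q-1}{2\nu},\qquad
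\ord_{s=1}L(J/\F_{q^2}K_q^+,s)\ge q-1.
\end{equation}
They converted these into bounds for Mordell-Weil ranks when $J$ is the Jacobian of a curve $g(x)-h(y)=t$, by adapting a construction of Berger \cite{Berger}. To our knowledge, large Mordell-Weil ranks in these towers were known only in such special families, where a surface is dominated by a product of curves; see also \cite{GU}.

In this paper we obtain the points for all elliptic curves. Take $F=k(t)$ and $f=t$, and let $J$ be an elliptic curve which is tame at infinity. (This is no condition if $p\ge5$.) Our main result, Theorem~\ref{thm:main}, gives constants $C,\delta>0$ such that
$$0\le\ord_{s=1}L(J/k'K_q^\pm,s)-\rk J(k'K_q^\pm)\le Cq^{1-\delta}$$
for all $q$, both signs, and all finite extensions $k'/k$. Under exactly the hypotheses of \eqref{eq:PU}, it follows (Corollary~\ref{cor:main}) that
$$\rk J(K_q^+)\ge\frac{q-1}{2\nu}-Cq^{1-\delta},\qquad
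\rk J(\F_{q^2}K_q^+)\ge q-1-Cq^{1-\delta}.$$
The theorem also covers abelian varieties with real multiplication which do not have potentially good reduction everywhere.

We also determine the true size of the ranks. Theorem~\ref{thm:exact} does so when $J$ is as above, is semistable at infinity, and has no affine symmetry. Theorem~\ref{thm:generic} does so over any $F$ for generic $f$, giving analytic ranks in every dimension and Mordell-Weil ranks for elliptic curves. In both settings the bounds \eqref{eq:PU} are asymptotically exact, and the ranks are $O(q^{1-\delta})$ when the parity condition fails.

One would like \eqref{eq:PU} to hold verbatim for Mordell-Weil ranks, for every $J$ and $f$. We do not prove this. The error term accounts for twists with multiple zeros, and we construct no points on a general abelian variety of dimension greater than one.

The method draws on earlier work. Darmon \cite{Darmon} observed that Ulmer's large ranks in Kummer towers are related to Heegner points; see \cite{Breuer,DT} for Heegner points in other towers. We use Qiu's Gross-Zagier formula \cite{Qiu}, which yields a point when a zero is simple. Equidistribution is a standard way to show that most zeros in a family with large monodromy are simple \cite{KatzTLFM,Ulmer05,Kowalski}. Our difficulty is that the family of twists is prescribed, so its monodromy may be small and its zeros may all be multiple. We classify the possible groups. After descent along the symmetries of $J$, multiple zeros can persist in only two cases, and in each of them Fourier inversion produces a surface dominated by a product of curves.

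The paper is arranged as follows. Section~\ref{s:tate} expresses both ranks cohomologically, and Section~\ref{s:points} describes our two sources of points. Section~\ref{s:analytic} bounds the analytic rank of almost every twist in terms of a monodromy group. The main theorem is proved in Section~\ref{s:main}, and exact asymptotics are derived in Section~\ref{s:exact}. Section~\ref{s:groups} is an appendix on linear groups and depends on nothing else in the paper.

\section{Tate classes and rational points}\label{s:tate}

\subsection{Notation}
We keep the notation above. Fix a prime $\ell\equiv1\pmod p$, a non-trivial character $\psi:\F_p\to\Ql^\times$, and an isomorphism $\Qlbar\cong\mathbb C$. We write $\LL_\psi(h)$ for the Artin-Schreier sheaf of a function $h$, and $G_F$ for the absolute Galois group of $F$. The word ``geometric'' refers to restriction to $G_{\kbar F}$. The exponent $\delta>0$ and all implied constants are independent of $q$ and $k'$. ``Almost all'' means with $O(q^{1-\delta})$ exceptions.

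\subsection{Admissible representations}
For an $\ell$-adic representation $\sigma$ of $G_F$, with middle extension sheaf $j_*\sigma$, put $H(\sigma)=H^1(\CC\times\kbar,j_*\sigma)$. Let $T(\sigma)\subset H(\sigma)$ be the sum of the generalized eigenspaces of Frobenius whose eigenvalues are roots of unity.

For an abelian variety $A/F$, write $VA=V_\ell A\otimes\Qlbar$. The analytic rank of $A$ over $k'F$ is the multiplicity of $1$ as an eigenvalue of $\Fr_{k'}$ on $H(VA)$, and the Kummer map $\kappa$ embeds $A(k'F)\otimes\Qlbar$ in the fixed space \cite{Ulmer14}. By Zarhin's theorem \cite{Zarhin}, $VA$ is semisimple and $\Hom(A,A')\otimes\Qlbar=\Hom_{G_F}(VA,VA')$.

\begin{defn}
A representation $\sigma$ of $G_F$ is \emph{admissible} if it is geometrically irreducible, it is a summand of some $VA$, and some inertia group has infinite image.
\end{defn}

By Weil restriction, the second condition is preserved by induction. Thus a twist of an admissible representation by a character of finite order is admissible.

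\begin{lemma}\label{lem:geom}
If $\sigma$ is admissible and $A/F$ is an abelian variety, then all geometric homomorphisms between $\sigma$ and $VA$ are equivariant over a finite constant extension of $F$. In particular, geometrically isomorphic admissible representations differ by a constant character of finite order.
\end{lemma}

\begin{proof}
By semisimplicity it suffices to treat the space $W$ of geometric homomorphisms $\sigma\to VA$. We have $\sigma\otimes W\subset VA$. Let $N$ be the monodromy operator at a place where $N\sigma\ne0$. On the Tate module of any abelian variety, the image of $N$ comes from the toric part of the semistable reduction, so an open subgroup of the decomposition group acts on it by the cyclotomic character. This applies to both $N\sigma$ and $N\sigma\otimes W$. Hence a power of Frobenius is trivial on $W$.
\end{proof}

Let $\sigma$ be a sum of admissible representations. Define $M(\sigma)\subset H(\sigma)$ to be the span of all classes $\phi_*\kappa(P)$, where $A$ is an abelian variety over $\kbar F$, $P\in A(\kbar F)$, and $\phi:VA\to\sigma$ is a geometric homomorphism. By the lemma, $M(\sigma)\subset T(\sigma)$, and both depend only on the geometric representation. They are additive and compatible with induction. If $\sigma$ is a summand of $VJ$, then by the lemma and Zarhin's theorem $M(\sigma)$ is the intersection of $H(\sigma)$ with the span of $\kappa(J(\kbar F))$.

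Suppose that $K/F$ is a finite geometric extension and that $VJ$ is a sum of representations $\rho$ which are admissible over $K$. Comparing multiplicities of the eigenvalue $1$ on $T$ and $M$ gives
\begin{equation}\label{eq:defect}
0\le\ord_{s=1}L(J/k'K,s)-\rk J(k'K)\le\sum_\rho\dim T(\rho|_K)/M(\rho|_K).
\end{equation}

\subsection{Characters}
For $\beta\in\kbar$, let $\chi_\beta$ be the character of $\LL_\psi(\beta f)$, and put $T_\beta=T(\rho\otimes\chi_\beta)$ and $M_\beta=M(\rho\otimes\chi_\beta)$. The characters of $\kbar K_q^\pm/\kbar F$ are the $\chi_\beta$ with $\beta^q\pm\beta=0$. For $K=K_q^\pm$ we therefore have
\begin{equation}\label{eq:decomp}
T(\rho|_K)=\bigoplus_{\beta^q\pm\beta=0}T_\beta,\qquad
M(\rho|_K)=\bigoplus_{\beta^q\pm\beta=0}M_\beta.
\end{equation}

\section{Two sources of rational points}\label{s:points}

\subsection{Surfaces dominated by a product of curves}
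\begin{lemma}\label{lem:DPC}
Let $X$ be a smooth curve over $\kbar F$ which is the generic fiber of a surface dominated by a product of curves. If $\sigma$ is admissible and is geometrically a constituent of $H^1_c(X\times\overline F,\Qlbar)$, then $M(\sigma)=T(\sigma)$.
\end{lemma}

\begin{proof}
A purely inseparable extension of $F$ affects neither the hypotheses nor the conclusion, so we may assume that $X$ has a smooth compactification. Let $A$ be its Jacobian. Since $\sigma$ has infinite geometric monodromy, it does not come from the boundary. By Lemma~\ref{lem:geom} it is a summand of $VA$ over a finite constant field. The Tate conjecture holds for a surface dominated by a product of curves, so BSD holds for $A$ over all large finite constant fields \cite[\S\S6, 8]{Ulmer14}. Thus Kummer classes span $T(VA)$.
\end{proof}

\subsection{Heegner points}
Let $F_1/F_0$ be a quadratic extension of global function fields of characteristic $p$, with involution $\tau$ and transfer map $\Ver$. It may be a constant extension.

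\begin{thm}[Qiu]\label{thm:Qiu}
Let $\sigma=\sigma_0|_{F_1}\otimes\Omega$ be admissible, where $\sigma_0$ is a two-dimensional representation of $G_{F_0}$, $\Omega$ is a character of $G_{F_1}$ of finite order, and $\det\sigma_0\cdot(\Omega\circ\Ver)$ is the cyclotomic character. If the $L$-function of $\sigma$ has a simple central zero, then $M(\sigma)$ contains a non-zero vector fixed by Frobenius.
\end{thm}

This is \cite[Thm.~1.2.1]{Qiu} in our language, and we recall the translation. Let $\pi$ be the cuspidal representation attached to $\sigma_0$. The root number is $-1$, so the set $\Sigma(\pi,\Omega)$ of \cite{Qiu} has odd cardinality. Take the incoherent quaternion algebra ramified at this set, with any of its places as $\infty$. After twisting $\pi$ and $\Omega$ by inverse constant characters, the central character of $\pi$ kills a uniformizer at $\infty$. Then $\pi$ belongs to a factor $A$ of the Jacobian of a modular curve \cite[\S1.2.4]{Qiu}. The theorem of Tunnell and Saito provides vectors with non-zero local periods. For these, Qiu's formula says that the height pairing of the associated Heegner points on $A$ and $A^\vee$ is a non-zero multiple of $L'(1/2,\pi,\Omega)$. Their Kummer classes, with coefficients in $\sigma$ and $\sigma^\vee(1)$, are therefore non-zero.

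Suppose that $\sigma$ is irreducible and $\sigma^\tau\cong\sigma^\vee(1)$. Then $\Ind_{F_1}^{F_0}\sigma$ has an invariant $\Qlbar(1)$-valued form, unique up to a scalar, for which $\sigma$ and $\sigma^\tau$ are isotropic. It is symmetric or alternating. In the second case $\sigma$ is called \emph{conjugate symplectic}.

\begin{prop}\label{prop:Heegner}
Let $\sigma$ be a two-dimensional, admissible, conjugate symplectic representation of $G_{F_1}$. If $1$ is a simple eigenvalue of Frobenius on $H(\sigma)$, then its eigenline lies in $M(\sigma)$.
\end{prop}

\begin{proof}
Put $\xi=(\det\sigma)(-1)$, so that $\sigma^\tau\cong\sigma\otimes\xi^{-1}$. Taking the determinant of the pairing between $\sigma$ and $\sigma^\tau$, which have even dimension, gives $\xi\circ\Ver=1$. Thus $\xi$ is a character of the quotient of idele class groups $C_{F_1}/C_{F_0}$, and it has finite order. The map $x\mapsto x/x^\tau$ embeds this compact quotient in $C_{F_1}$. Hence $\xi=\Omega/\Omega^\tau$ for a character $\Omega$ of finite order.

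Now $\sigma\otimes\Omega^{-1}$ is $\tau$-invariant, so it extends to a representation $\sigma_0$ of $G_{F_0}$, and $\Ind\sigma=\sigma_0\otimes\Ind\Omega$. The product of the determinant form on $\sigma_0$ and the hyperbolic symmetric form on $\Ind\Omega$ is alternating. Its multiplier is $\det\sigma_0\cdot(\Omega\circ\Ver)$, which is cyclotomic on $G_{F_1}$. By Schur's lemma this form is proportional to the given alternating form, so its multiplier is cyclotomic on $G_{F_0}$. Theorem~\ref{thm:Qiu} applies.
\end{proof}

\section{Analytic ranks}\label{s:analytic}

\subsection{The Fourier transform}\label{ss:FT}
Let $\rho$ be an admissible representation of $G_F$, defined over $\Ql$, with a perfect alternating pairing to $\Ql(1)$. Assume that the sheaf $\HH=f_*j_*\rho$ on the affine $t$-line is geometrically irreducible and satisfies one of the following.
\begin{enumerate}
\item[(i)] It is tame at infinity. We put $Z=\{0\}$.
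\item[(ii)] It has rank two, and wild inertia at infinity acts through $\LL_\psi(at)\oplus\LL_\psi(-at)$ with $a\ne0$. We put $Z=\{\pm a\}$.
\end{enumerate}
Case (ii) is needed only for the descent in Subsection~\ref{ss:descent}.

Let $\GG$ be the Fourier transform of $\HH$, restricted to $\A^1\setminus Z$. We use the following facts from \cite{Laumon} and \cite[Ch.~7]{KatzESDE}.
\begin{enumerate}
\item[(F1)] The sheaf $\GG$ is lisse, geometrically irreducible, and pure of weight $0$, with stalks $\GG_\beta=H(\rho\otimes\chi_\beta)$. Its rank $n$ is the degree of the finite part of the conductor of $\HH$. Cup product gives $\GG^\vee\cong[-1]^*\GG$.
\item[(F2)] It is tame at each $z\in Z$. Let $\gamma_z$ generate the local monodromy. In case (ii), $\gamma_z-1$ has rank $1$. In case (i), $\gamma_0-1$ has the same rank as $\HH$. Apart from trivial blocks of size one, the Jordan blocks of $\gamma_0$ are those of $\HH$ at infinity, with each unipotent block lengthened by one.
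\item[(F3)] At infinity, $\GG\cong\bigoplus_{s\in\kbar}\LL_\psi(s\beta)\otimes\Phi_s$. Here $\Phi_s$ has slopes $<1$ and rank equal to the conductor exponent of $\HH$ at $s$. It is tame if and only if $\HH$ is tame at $s$, and then it has the Jordan blocks of the local monodromy of $\HH$ at $s$ modulo invariants.
\item[(F4)] The Fourier transform is invertible. It commutes with $[-1]^*$, exchanges translations with twists by the $\LL_\psi(c\beta)$, and takes additive convolution to tensor product.
\end{enumerate}
In (F2) and (F3), eigenvalues are matched up to inversion.

Let $G\subset\GL(V)$ be the geometric monodromy group of $\GG$, where $V=\Qlbar^{\,n}$. Its identity component $G^0$ is semisimple \cite[1.3.9]{Deligne}. By class field theory, $\det\GG$ is a character of finite order times a constant character, and the duality in (F1) forces the latter to have finite order. So $G^0$ is also the identity component of the arithmetic monodromy group \cite[1.3.12]{Deligne}.

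\subsection{Self-dual characters}
The first assertion below is the mechanism behind \eqref{eq:PU}, from \cite{Ulmer07}.

\begin{lemma}\label{lem:selfdual}
Suppose that $n$ is odd, that $\beta\notin Z\cup\{0\}$, and that $\beta^{q'}=-\beta$ for a power $q'$ of $r$. Then $\Fr_{q'}^2$ has eigenvalue $1$ on $\GG_\beta$. If moreover $\dim\rho=2$ and $\dim T_\beta\le1$, then $M_\beta=T_\beta$.
\end{lemma}

\begin{proof}
Take $F_0=\F_{q'}F$ and $F_1=\F_{q'^2}F$. The representation $\Ind\chi_\beta$ is dihedral, so $\rho\otimes\chi_\beta$ is conjugate symplectic. Thus $\Fr_{q'}$ preserves a symmetric form on $\GG_\beta\oplus\GG_{-\beta}$ and exchanges the two isotropic summands. Its determinant is $(-1)^n=-1$, so it has eigenvalues $1$ and $-1$. This gives the first assertion. The second follows from Proposition~\ref{prop:Heegner}.
\end{proof}

\subsection{Equidistribution}
The next lemma follows the method of Serre \cite{Serre}.

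\begin{lemma}\label{lem:Cheb}
Let $\VV$ be a lisse $\Ql$-sheaf on $\Gm$ over $k$, with arithmetic monodromy group $\mathbf G$. Suppose that $\mathbf G^0$ is semisimple of dimension $d>0$. Let $X\subset\mathbf G$ be Zariski closed, nowhere dense, and stable under conjugation. Then $\Fr_{q,w}\in X$ for $O(q^{1-1/(2d)})$ points $w\in\F_q^\times$.
\end{lemma}

\begin{proof}
The geometric monodromy group is normal in $\mathbf G$ with abelian quotient, so it contains $\mathbf G^0$. A compact Zariski dense subgroup of a semisimple group over $\Ql$ is open. Thus the image $\Gamma$ of the fundamental group and its geometric subgroup are both open in $\mathbf G(\Ql)$.

Let $\Gamma_m$ and $X_m$ be the reductions of $\Gamma$ and $X\cap\Gamma$ modulo $\ell^m$. By \cite[\S3]{Serre}, $|\Gamma_m|\asymp\ell^{md}$ and $|X_m|=O(\ell^{m(d-1)})$. Expand the characteristic function of $X_m$ in irreducible characters $\chi$ of $\Gamma_m$. The coefficient of $\chi$ is at most $\chi(1)|X_m|/|\Gamma_m|$ in absolute value. The geometrically trivial $\chi$ have degree one and are bounded in number. The others have bounded slopes at $0$ and $\infty$, so the Riemann hypothesis gives $\sum_w\chi(\Fr_{q,w})=O(\chi(1)q^{1/2})$. The number we seek is therefore $O(q\ell^{-m}+q^{1/2}\ell^{m(d-1)})$. Choose $m$ with $\ell^{md}\asymp q^{1/2}$.
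\end{proof}

\subsection{The rank of almost every twist}\label{ss:generic}
Let $\theta$ be an automorphism of the Dynkin diagram of $G^0$. It acts on the Lie algebra of a maximal torus. Let $S_\theta$ be the subtorus corresponding to the fixed space, and put $m(\theta)=\dim V^{S_\theta}$.

For $\beta\notin Z\cup\{0\}$, let $q'=q^l$ be the least power of $q$ with $l\ge1$ and $\beta^{q'}\in\{\beta,-\beta\}$. Then $\Fr_{q'}$ acts on $\GG_\beta\oplus\GG_{-\beta}\cong V\oplus V^\vee$ and normalizes $G^0$. Let $\theta_\beta$ be the resulting diagram automorphism. It carries $V$ to $V$ if $\beta^{q'}=\beta$, and to $V^\vee$ otherwise.

\begin{prop}\label{prop:generic}
Suppose that $G$ is infinite. Let $Y\subset\kbar$ be a finite Galois-stable subgroup containing $Z$. If $Y\neq0$, assume that for each $z\in Z$ the closed normal subgroup of $G$ generated by $\gamma_z$ contains $G^0$. Then $\dim T_\beta\le m(\theta_\beta)$ for almost all $\beta$ with $\beta^q\pm\beta\in Y$.
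\end{prop}

\begin{proof}
Put $\pi(\beta)=\prod_{y\in Y}(\beta-y)^2$. Then $\pi:\A^1\setminus Y\to\Gm$ is finite \'etale, with fibers $\{\pm(\beta+y):y\in Y\}$. If $\beta^q\pm\beta\in Y$, then $\pi(\beta)\in\F_q$. Let $\VV=\pi_*\GG$, with arithmetic monodromy group $\mathbf G$. Its stalk is the sum of the pairs $\GG_{\beta+y}\oplus\GG_{-\beta-y}$. The group $\mathbf G^0$ lies in $(G^0)^Y$ and projects onto each factor, so it is semisimple.

We claim that $\mathbf G^0=(G^0)^Y$. This is clear if $Y=0$. Otherwise, let $N_z$ be the closed normal subgroup of the geometric monodromy group of $\pi^*\VV$ generated by inertia at $z\in Z$. It acts trivially on the pair indexed by $y$ unless $z+y\in Z$, and its image on the pair $y=0$ contains $G^0$. In case (i), $N_0$ acts only on that pair. In case (ii) the same holds for $[N_a,N_{-a}]$, since $2a\ne-2a$. So $\mathbf G^0$ contains one factor, and by symmetry it contains all of them.

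Choose $L$ divisible by $(2|Y|)!$ and by the order of every root of unity whose degree over $\Ql$ is at most the rank of $\VV$. For a summand $W=\GG_{\pm(\beta+y)}$ of the stalk and $x\in\mathbf G$, let $t_W(x)$ be the multiplicity of the eigenvalue $1$ of $x^L$ on $W$. This function is upper semicontinuous. Let $X$ be the set of $x$ at which some $t_W$ exceeds its minimum on $\mathbf G^0x$. By Lemma~\ref{lem:Cheb}, $x=\Fr_{q,\pi(\beta)}$ lies outside $X$ for almost all $\beta$.

Fix such a $\beta$ and take $W=\GG_\beta$, so that $\dim T_\beta=t_W(x)$. Let $g$ run through the factor $G^0$ acting on $\GG_\beta\oplus\GG_{-\beta}$. This pair has an orbit of length $l$ under $x$, so $(gx)^l$ acts on it as $gx^l$. Choose $g_0$ such that $g_0x^l$ normalizes a Borel subgroup and a maximal torus in it. Then $g_0x^l$ commutes with $S=S_{\theta_\beta}$. For general $s\in S$, the element $(sg_0x^l)^{L/l}$ has no eigenvalue $1$ on the non-zero weight spaces of $S$. Hence $t_W(x)\le t_W(sg_0x)\le m(\theta_\beta)$.
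\end{proof}

\section{Mordell-Weil ranks over rational function fields}\label{s:main}
In this section $F=k(t)$ and $f=t$. In the first three subsections, $\rho$ is a two-dimensional representation as in Subsection~\ref{ss:FT} which is not geometrically isomorphic to any of its non-trivial translates. Its geometric monodromy group is $\SL_2$, so it is admissible over every finite extension.

\subsection{The monodromy group}
\begin{prop}\label{prop:monodromy}
Suppose that $G$ is infinite. Then either $G^0$ is irreducible on $V$, or all its irreducible constituents have dimension two. For each $z\in Z$, the closed normal subgroup generated by $\gamma_z$ contains $G^0$.
\end{prop}

\begin{proof}
We first show that a representation of $G$ on which all the $\gamma_z$ act trivially is a sum of characters $\LL_\psi(c\beta)$. An irreducible constituent $\WW$ is lisse on $\A^1$ with slopes $\le1$ at infinity, so every twist $\WW\otimes\LL_\psi(c\beta)$ has non-negative Euler characteristic. If no twist had non-zero $H^2_c$, then the Fourier transform of $\WW$ would vanish. So some twist is trivial.

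The irreducible constituents of $V$ under $G^0$ have a common dimension $b\ge2$. Let $e\in\{1,2\}$ be the rank of $\gamma_z-1$, and suppose that $b>e$. Every irreducible $G^0$-submodule then contains a non-zero vector fixed by $\gamma_z$, and so is stable under $\gamma_z$. It follows that $\gamma_z$ acts on each isotypic component $V_1\otimes V_2$ in the form $\gamma'\otimes1$, and so commutes with $\en_{G^0}(V)$. This algebra is thus a sum of characters $\LL_\psi(c\beta)$. By (F4) and our hypothesis on translates, only $c=0$ can occur in $\en(V)$, and it occurs once. Hence $G^0$ is irreducible. The only other possibility is $b=e=2$.

Let $N$ be the closed normal subgroup generated by $\gamma_z$. In case (i), the first paragraph shows that $G/N$ is finite. In case (ii), $e=1$ and $G^0$ is irreducible. A simple factor of $G^0$ not contained in $N$ would commute with $\gamma_z$, and so would fix the line $(\gamma_z-1)V$. This is impossible.
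\end{proof}

If $G^0$ is irreducible and $n\ge3$, then by (F2) Lemma~\ref{lem:groups} applies to $G^0$ and $\gamma_z$. We refer to its four cases as types (1)--(4).

\subsection{Small monodromy}
\begin{prop}\label{prop:small}
If $G$ is finite or of type \textup{(4)}, then $M_\beta=T_\beta$ for every $\beta\in\kbar$.
\end{prop}

\begin{proof}
We find a curve $X$ over $\kbar(t)$ such that $\rho$ occurs in its $H^1_c$, and such that its total space is dominated by a product of curves after each base change $t=u^q-u$. Lemma~\ref{lem:DPC} and \eqref{eq:decomp} then give the result.

Suppose that $G$ is finite. Let $h:U\to\A^1\setminus Z$ be a connected finite \'etale cover over $\kbar$ which trivializes $\GG$. By Fourier inversion, $\rho$ occurs in $H^1_c(U,\LL_\psi(-th))$, and hence in $H^1_c$ of the curve
$$X:\quad w^p-w=-t\,h(y),\qquad y\in U.$$
This curve is geometrically irreducible, as only finitely many $\LL_\psi(ch)$ are trivial. Project the surface $w^p-w=-(u^q-u)h(y)$ to $U$. The geometric generic fiber is a smooth one-dimensional subgroup of $\mathbb G_a^2$, and so a union of affine lines. The surface is therefore dominated by $U'\times\A^1$ for a finite, possibly inseparable, cover $U'$ of $U$.

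Suppose now that $G$ is of type (4). Then $Z=\{0\}$, and $G$ lies in the normalizer of $G^0$, which is $\Sym^2\GL_3\cong\GL_3/\{\pm1\}$. The geometric fundamental group of $\Gm$ has $2$-cohomological dimension one. So geometrically $\GG\cong\Sym^2\WW$ for a lisse sheaf $\WW$ of rank three, unique up to the quadratic Kummer character. Since $p$ is odd, $\WW$ is tame at $0$ and has slopes $\le1$ at infinity. Exactly one of the two choices has local monodromy $\diag(-1,1,1)$ at $0$. We take this one; by uniqueness its isomorphism class is stable under Frobenius.

The inverse Fourier transform of the middle extension of $\WW$ has rank one, with quadratic monodromy at infinity. It is stable under Frobenius, so by class field theory it has finite order. Let $h:\mathcal D\to\mathbb P^1$ be the cyclic cover it defines. The poles of $h$ have order two. Since $\GG\subset\WW\otimes\WW$, (F4) shows that $\rho$ occurs in the convolution of $h_*\Qlbar$ with itself, that is, in $H^1_c$ of the affine curve
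$$X:\quad h(x)+h(y)=t.$$
This is one of the curves of \cite[Thm.~3.1.2]{PU}. After base change, its total space is dominated by the square of the curve $w^q-w=h(x)$.
\end{proof}

\subsection{Orthogonal monodromy}
\begin{prop}\label{prop:orth}
Suppose that $G$ is of type \textup{(3)}. Then $\rho$ is geometrically invariant under an involution $\iota:t\mapsto c-t$ with $c\in k$. If $\beta\notin Z\cup\{0\}$ and $\dim T_\beta\le m(\theta_\beta)$, then $M_\beta=T_\beta$.
\end{prop}

\begin{proof}
The group $G$ preserves the $G^0$-invariant symmetric form up to scalars. Thus geometrically $\GG^\vee\cong\GG\otimes\LL$, where $\LL$ has rank one, is tame on $Z$, and has slope $\le1$ at infinity. We claim that $\LL$ is unramified on $Z$. In case (ii) this holds because $1$ is an eigenvalue of $\gamma_z$ of multiplicity at least $n-1>n/2$.

In case (i), $\LL$ is the product of some $\LL_\psi(c\beta)$ and a tame character $\chi$, and we must show that $\chi=1$. Let $s$ be a point where inertia has infinite image under $\rho$. The local monodromy there is $\eta\otimes U_2$, with $U_2$ a unipotent block of size two and $\eta^2=1$. If $s=\infty$, then $\gamma_0$ has a unique Jordan block of size $>1$. Its character is $\eta$, so $\eta^{-1}=\eta\chi$ and $\chi=1$. If $s$ is finite, then $\Phi_s$ is either trivial of rank one or $\eta\otimes U_2$ with $\eta$ quadratic, and $\Phi_s^\vee\cong\Phi_{s'}\otimes\chi$ for some $s'$. As $\det\rho$ is geometrically trivial, these are the only possibilities for a tame $\Phi_{s'}$ which has rank one or is not semisimple. Again $\chi=1$.

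By (F1) and (F4), $\rho$ is geometrically invariant under some $\iota:t\mapsto c-t$. This involution is unique, since $\rho$ has no translation symmetry, so $c\in k$. Translating $t$ only twists $\GG$ by a character of finite order, so we may assume that $c=0$. Then $\iota^*$ is a geometric isomorphism $\GG\to[-1]^*\GG$. The form $\langle x,y\rangle=x\cup\iota^*y$ on $\GG$ is $G$-invariant, and hence symmetric.

Let $q'$ be as in Subsection~\ref{ss:generic}, and put
$$F_0=\F_{q'}(t^2),\qquad F_1=\F_{q'}(\beta t).$$
The extension $F_1/F_0$ is geometric with involution $\iota$, and $\chi_\beta$ is defined over $F_1$. There is an admissible representation $\rho'$ of $G_{F_1}$ geometrically isomorphic to $\rho$. Indeed, if $\beta\in\F_{q'}$ we may take $\rho$. Otherwise the induction of $\rho$ from $\F_{q'^2}(t)$ to $F_1$ is geometrically $\rho\oplus\rho$, and since $G_k$ is procyclic, any irreducible constituent will do.

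Put $\sigma=\rho'\otimes\chi_\beta$. By Lemma~\ref{lem:geom}, after a constant twist of finite order we have $\sigma^\iota\cong\sigma^\vee(1)$. The resulting Frobenius-invariant form on $H(\sigma)=\GG_\beta$ is proportional to $\langle\,,\rangle$. Cup product on $H^1$ reverses the sign of a pairing, so $\sigma$ is conjugate symplectic. So is its twist by the constant quadratic character.

The Frobenius of $F_1$ acts on $\GG_\beta$ by an orthogonal transformation $\phi$. Up to a scalar, $\phi$ is $\Fr_{q'}$ or $\iota^*\Fr_{q'}$. As $\iota^*$ commutes with $G$, the diagram automorphism induced by $\phi$ is $\theta_\beta$. If $n$ is odd, then $\phi$ has an eigenvalue $\pm1$ and $\dim T_\beta\le1$. If $n$ is even and $T_\beta\ne0$, then $\theta_\beta\ne1$, so $\det\phi=-1$. In that case $1$ and $-1$ are both eigenvalues, and $\dim T_\beta\le2$. So in all cases $T_\beta$ is spanned by eigenlines for simple eigenvalues $\pm1$. Now apply Proposition~\ref{prop:Heegner} to $\sigma$ and its constant quadratic twist.
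\end{proof}

\subsection{Descent along translations}\label{ss:descent}
We now drop the hypothesis on translates.

\begin{lemma}\label{lem:descent}
Let $\rho$ be a two-dimensional admissible representation over $\Ql$ with cyclotomic determinant, tame at infinity. There is a separable additive polynomial $B\in k[t]$ such that $\rho$ descends to a representation $\rho_1$ of $G_{k(t_1)}$, $t_1=B(t)$, which satisfies the hypotheses of the preceding three subsections. The characters of $\kbar K_q^\pm/\kbar(t_1)$ are the $\LL_\psi(\beta t_1)$ with $\beta^q\pm\beta\in Y$, where $Y$ is a fixed finite Galois-stable subgroup of $\kbar$ containing the set $Z$ of $\rho_1$.
\end{lemma}

\begin{proof}
Let $\Delta$ be the group of translations which preserve $\rho$ geometrically. It is Galois-stable. It is finite because it permutes the finite ramification points of $\rho$, and there is at least one of these. Put $B(t)=\prod_{c\in\Delta}(t-c)$.

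As $|\Delta|$ is odd, the isomorphisms between $\rho$ and its translates can be scaled over $\Ql$ to have determinant one. They then form a central extension of $\Delta$ by $\{\pm1\}$, which has a unique splitting. This descent datum is canonical, and so compatible with Frobenius. It defines $\rho_1$, with cyclotomic determinant. As a summand of $\Ind\rho$, the representation $\rho_1$ is admissible. A translation preserving $\rho_1$ lifts to an element of $\Delta$, so it is trivial.

Write $B=\sum b_it^{p^i}$ and $B^*(\beta)=\sum(b_i\beta)^{1/p^i}$, and let $Y=\ker B^*$. The pull-back of $\LL_\psi(\beta t_1)$ is $\LL_\psi(B^*(\beta)t)$, and $B^*$ commutes with the $q$-th power map. This gives the description of the characters. Finally, wild inertia at infinity acts on $\rho_1$ through $\Delta$ with trivial determinant, and so by $\LL_\psi(\pm at_1)$ for some $a\in Y$. Thus (i) or (ii) holds.
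\end{proof}

\subsection{High ranks}
We say that $J$ has \emph{real multiplication} if $\en_F(J)\otimes\Q$ contains a totally real field $R$ of degree $\dim J$ which is fixed pointwise by a Rosati involution.

\begin{thm}\label{thm:main}
Let $k$ be a field with $r$ elements and odd characteristic. Let $J/k(t)$ be an elliptic curve, or an abelian variety with real multiplication which does not have potentially good reduction everywhere. Suppose that $J$ is at worst tamely ramified at infinity. For $q=r^\nu$, let $K_q^\pm=k(u)$ with $u^q\pm u=t$. There are constants $C,\delta>0$ such that
$$0\le\ord_{s=1}L(J/k'K_q^\pm,s)-\rk J(k'K_q^\pm)\le Cq^{1-\delta}$$
for all $\nu\ge1$, both signs, and all finite extensions $k'/k$.
\end{thm}

\begin{proof}
An isotrivial elliptic surface is dominated by a product of curves, so BSD holds in that case. Any other elliptic curve has a place of potentially multiplicative reduction, and falls under the second hypothesis with $R=\Q$.

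Choose $\ell$ split in $R(\mu_p)$. Then $V_\ell J$ is the sum of $g=\dim J$ two-dimensional representations $\rho$ with cyclotomic determinant. At a place which is not potentially good, $R$ acts on the rational character group of the torus in the semistable reduction, so the torus has dimension $g$. Thus inertia has infinite image in each $\rho$. By semisimplicity each $\rho$ has geometric monodromy $\SL_2$ and is admissible.

By \eqref{eq:defect} and Lemma~\ref{lem:descent}, it suffices to prove, for each $\rho_1$, that $M_\beta=T_\beta$ for almost all $\beta$ with $\beta^q\pm\beta\in Y$. If $G$ is finite, this is Proposition~\ref{prop:small}. Otherwise, by Propositions~\ref{prop:monodromy} and~\ref{prop:generic}, we may assume that $\beta\notin Y$ and $\dim T_\beta\le m(\theta_\beta)$.

Suppose that the constituents of $G^0$ have dimension two. The sum of the positive coroots is fixed by $\theta_\beta$ and has weights $\pm1$ on $V$, so $T_\beta=0$. In the remaining case, $G^0$ is irreducible and $n\ge3$. In type (1) we again have $T_\beta=0$. In type (2), $T_\beta=0$ if $\beta^{q'}=\beta$, and Lemma~\ref{lem:selfdual} applies if $\beta^{q'}=-\beta$. Types (3) and (4) are covered by Propositions~\ref{prop:orth} and~\ref{prop:small}.
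\end{proof}

The Frobenius traces of the $g$ summands $\rho$ are conjugates of one system of elements of $R$. Their twisted $L$-functions therefore have the same degree $n$, and the finite part of the conductor of $J$ has degree $gn$. Applying \cite[Thm.~2.7.1]{PU} to each summand gives the following.

\begin{cor}\label{cor:main}
Let $J$ be as in Theorem~\ref{thm:main}, of dimension $g$. Suppose that the finite part of its conductor has degree $gn$ with $n$ odd. Then
$$\rk J(K_q^+)\ge g\,\frac{q-1}{2\nu}-Cq^{1-\delta},\qquad
\rk J(\F_{q^2}K_q^+)\ge g(q-1)-Cq^{1-\delta}.$$
The same bounds hold with $K_{q^2}^-$ in place of $K_q^+$.
\end{cor}

For instance, when $p\ge5$ this applies to every curve $y^2=x^3+a(t)x+b(t)$, with $a,b\in k[t]$, whose discriminant is squarefree of odd degree.

\section{Examples---exact asymptotics}\label{s:exact}

\subsection{Preliminaries}\label{ss:count}
Put $\eta=1$ if we consider $K_q^+$ and $n$ is odd, and $\eta=0$ otherwise. Let $\rho$ be as in case (i) of Subsection~\ref{ss:FT}. Suppose that $\dim T_\beta\le\eta$ for almost all $\beta$ with $\beta^q\pm\beta=0$. Then the central order of vanishing of the $L$-function of $\rho$ is
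\begin{equation}\label{eq:count}
\eta\,\frac{q}{2\nu}+O(q^{1-\delta})\quad\text{over }K_q^\pm,\qquad
\eta q+O(q^{1-\delta})\quad\text{over }k'K_q^\pm\quad(k'\supset\F_{q^2}).
\end{equation}
Indeed, the lower bounds are \cite[Thm.~2.7.1]{PU}. For the upper bounds, the Galois orbit of $\beta$ contributes at most $\dim T_\beta$ zeros, and all but $O(q^{2/3})$ roots of $\beta^q+\beta$ have degree $2\nu$ over $k$.

\subsection{Abelian varieties without symmetry}
\begin{thm}\label{thm:exact}
Let $J/k(t)$ be a non-isotrivial abelian variety as in Theorem~\ref{thm:main}, semistable at infinity, whose conductor has finite part of degree $gn$. Suppose that $\Hom_{\kbar(t)}(\alpha^*J,J)=0$ for every $\alpha:t\mapsto\pm t+c$ other than the identity. Then the analytic and Mordell-Weil ranks of $J$ are both $g$ times the quantities in \eqref{eq:count}.
\end{thm}

\begin{proof}
By Lemma~\ref{lem:geom} and Zarhin's theorem, no such $\alpha$ preserves a summand $\rho$ geometrically. By (F2), $\gamma_0$ is a non-trivial unipotent element, so $G$ is infinite and not of type (4). Proposition~\ref{prop:orth} excludes type (3). In the remaining cases, the proof of Theorem~\ref{thm:main} gives $\dim T_\beta\le\eta$ for almost all $\beta$. Apply \eqref{eq:count} and Theorem~\ref{thm:main}.
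\end{proof}

The hypothesis on symmetries cannot be dropped. The curve $y^2=x(x+16b^2)(x+t^2)$ of \cite[\S7.3]{PU} is invariant under $t\mapsto-t$, and it has rank $q-1$ over $\F_qK_q^-$.

\subsection{Generic functions on an arbitrary curve}
Let $F=k(\CC)$ be arbitrary. Call a geometric point of $\CC$ \emph{special} if it is not a pole of $f$ and it is a critical point of $f$ or a point of bad reduction of $J$. Adapting \cite[\S6.6]{PU}, we call $f$ \emph{generic} if
\begin{itemize}
\item its non-polar critical points are simple and are points of good reduction, and
\item the differences $f(x)-f(x')$, taken over ordered pairs of distinct special points, are pairwise distinct.
\end{itemize}
Conditions of this kind are used to compute monodromy groups in \cite[\S7.10]{KatzESDE}.

\begin{lemma}
Let $D$ be an effective divisor of degree at least $2g_\CC+3$ with multiplicities prime to $p$. The generic functions with polar divisor $D$ contain a dense open subset of $H^0(\CC\times\kbar,\mathcal O(D))$.
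\end{lemma}

\begin{proof}
By Riemann-Roch, every subscheme of length at most four imposes independent conditions. So on a dense open set the polar divisor is $D$ and the first condition holds. Over this set the special points $x$ form a finite \'etale cover, and the differential of $f\mapsto f(x)$ is evaluation at $x$. Evaluations at up to four distinct points are independent. Since $p$ is odd, each coincidence between differences therefore holds only on a divisor.
\end{proof}

\begin{thm}\label{thm:generic}
Let $J/F$ be an everywhere tame abelian variety such that $VJ$ is irreducible on every open subgroup of $G_{\kbar F}$. Let $f$ be generic, with poles of order prime to $p$. Suppose that $J$ is semistable at some pole of $f$ and has conductor exponent one at some special point $x_0$. Then $n$ has the parity of the degree of the conductor of $J$ away from the poles, and the analytic ranks of $J$ are given by \eqref{eq:count}. If $J$ is an elliptic curve, so are its Mordell-Weil ranks.
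\end{thm}

For an elliptic curve with $p\ge5$, the parity hypothesis of \eqref{eq:PU} supplies $x_0$, and hence also the irreducibility.

\begin{proof}
Take $\rho=V_\ell J$. Over the Galois closure of $f$, the sheaf $\HH$ is the sum of the conjugates of $\rho$. Inertia at $s_0=f(x_0)$ acts by a transvection on one conjugate and trivially on the others. So the conjugates are pairwise non-isomorphic, and $\HH$ is geometrically irreducible. It is also tame everywhere. Each critical point contributes $2\dim J$ to $n$, which gives the parity. The semistable pole gives $\HH$ a unipotent block at infinity, so $G$ is infinite by (F2).

Write $V=\bigoplus V_s$ as in (F3), and note that $\dim V_{s_0}=1$. Wild inertia at infinity acts on the spaces $\Hom(V_s,V_{s'})$ with $s\neq s'$ by distinct non-trivial characters. A $G$-stable subspace of $\en(V)$ therefore contains each off-diagonal component of each of its elements.

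Apply this to $\mathcal A=\en_{G^0}(V)$, which is a product of matrix algebras of equal size. It has no element of rank one, so the line $V_{s_0}$ is $\mathcal A$-stable. Hence $\mathcal A$ is a product of fields, and $V_{s_0}$ lies in a single $G^0$-constituent. Off-diagonal components are nilpotent, so they vanish on $\mathcal A$. Thus $\mathcal A$ is tame on $\Gm$, and inertia at infinity permutes the constituents transitively. It also preserves $V_{s_0}$. We conclude that $G^0$ is irreducible.

The Lie algebra of $G^0$ does not preserve $V_{s_0}$, so it contains a non-zero element of some $\Hom(V_{s_0},V_s)$ with $s\ne s_0$. Thus $G^0$ contains a transvection. An irreducible connected semisimple group containing a transvection is $\SL(V)$ or $\Sp(V)$ \cite[Thm.~1.4]{KatzESDE}. For these groups $m(\theta_\beta)\le\eta$. Proposition~\ref{prop:generic}, with $Y=0$, now gives \eqref{eq:count}. For an elliptic curve, Lemma~\ref{lem:selfdual} shows that $M_\beta=T_\beta$ for almost all $\beta$, and \eqref{eq:defect} gives the last assertion.
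\end{proof}

\section{Appendix: Linear groups normalized by a bireflection}\label{s:groups}
Guralnick and Saxl \cite[\S7]{GS} classified primitive linear groups containing an element with an eigenspace of small codimension. We give a direct proof of the case we need.

\subsection{The classification}
Let $H\subset\GL(V)$ be a connected, semisimple, irreducible group over $\mathbb C$, with $n=\dim V\ge3$. Let $\theta$ range over the diagram automorphisms which carry $V$ to $V$ or $V^\vee$. As before, $m(\theta)$ is the dimension of the subspace fixed by the $\theta$-invariant subtorus of a maximal torus.

\begin{lemma}\label{lem:groups}
Suppose that $\gamma\in\GL(V)$ normalizes $H$ and that $\gamma-1$ has rank $1$ or $2$. Then one of the following holds.
\begin{enumerate}
\item The dimension $n$ is even and $m(\theta)=0$ for all $\theta$.
\item $H=\SL(V)$ with $n$ odd. Here $m(1)=0$, and $m(\theta)=1$ for $\theta\ne1$.
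\item $H$ preserves a non-degenerate symmetric form. Either $n$ is odd and $m(\theta)=1$, or $H=\SO(V)$ with $n$ even, $m(1)=0$, and $m(\theta)=2$ for $\theta\ne1$.
\item $H=\Sym^2\SL_3$ and $\gamma$ is conjugate to $\Sym^2\diag(-1,1,1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The element $\gamma$ is not a scalar, so it acts non-trivially on $\h=\operatorname{Lie}H$. Put $\mathfrak p=(\Ad\gamma-1)\h$ and $c=\dim\mathfrak p$. Every element of $\mathfrak p$ maps $\ker(\gamma-1)$ into $(\gamma-1)V$, and so has rank at most four.

Suppose first that $\h$ is not simple, and write $V=\bigotimes V_i$ accordingly. If $\gamma$ preserves each factor, then it is non-scalar on one of them, say $V_1$. The rank of $\gamma-1$ is then at least $n/\dim V_1$, so $V=V_1\otimes\mathbb C^2$. Suppose instead that $\gamma$ moves a factor $V_1$, of dimension $b$. Let $X$ be a general semisimple element of the corresponding ideal, with eigenvalue multiplicities $e_j$ on $V_1$. Then $(\Ad\gamma-1)X$ has rank $(n/b^2)(b^2-\sum e_j^2)$. If $b\ge3$ there are at least three eigenvalues, and this rank is at least six. So $b=2$ and $n\le8$. Altogether, either $H=\SO_4$, or the number of two-dimensional factors is odd. In the latter case the sum of their positive coroots is fixed by $\theta$ and has odd weights on $V$, so (1) holds.

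Now let $\h$ be simple. Choose a Hermitian form on $V$ invariant under a compact form of $H$. Let $P$ and $P'$ be the orthogonal projections onto $(\gamma-1)V$ and $\ker(\gamma-1)^\perp$. For $X\in\mathfrak p$ we have $(1-P)X(1-P')=0$. In the Hilbert-Schmidt norm, this gives
$$\|X\|^2\le\|PX\|^2+\|XP'\|^2.$$
Extend an orthonormal basis of $\mathfrak p$ to an orthonormal basis $\{X_i\}$ of $\h$. By Schur's lemma, $\sum X_iX_i^*$ and $\sum X_i^*X_i$ both equal the scalar $\dim\h/n$. Summing the inequality, we find that
\begin{equation}\label{eq:casimir}
cn\le4\dim\h.
\end{equation}

If $\Ad\gamma$ is unipotent, then $c$ is at least the dimension of the minimal nilpotent orbit. Otherwise $c$ is at least the codimension of a proper reductive subalgebra, namely the fixed algebra of the semisimple part. The standard values of these numbers and \eqref{eq:casimir} give the following bounds.
$$\begin{array}{c|ccccccccc}
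\h&A_l\ (l\ne3)&A_3&B_l,C_l&D_l&G_2&F_4&E_6&E_7&E_8\\ \hline
c\ge&2l&5&2l&2l-1&6&16&22&34&58\\
n\le&2l+4&12&4l+2&4l&9&13&14&15&17
\end{array}$$
The groups $\SL(V)$, $\Sp(V)$, and $\SO(V)$ fall under (1)--(3), by inspection of their weights. Up to duality, the other representations within these bounds are as follows.

\emph{The representations $\Sym^3$ and $\Sym^5$ of $A_1$, the spin representations of $B_3$ and $B_4$, a half-spin representation of $D_5$, and the primitive part of $\Lambda^3$ for $C_3$.} These have no zero weight. For $D_5$ this remains true on the torus of $B_4$. They fall under (1).

\emph{The representation $\Sym^4$ of $A_1$ and the seven-dimensional representation of $G_2$.} These are orthogonal with a one-dimensional zero weight space, and fall under (3).

\emph{The adjoint representations of $A_2$ and $B_2$, $\Sym^2$ of $A_3$, $\Lambda^2$ of $A_4$, and the primitive part of $\Lambda^2$ for $C_3$.} Here \eqref{eq:casimir} gives $c\le4,4,6,9,6$ respectively. The automorphism $\Ad\gamma$ is inner: for $A_2$ an outer automorphism has $c\ge5$, and for $A_3$ and $A_4$ the representation is not self-dual. So up to a scalar, $\gamma$ comes from a pseudo-reflection in type $A$, from a long root element or $\diag(1,-1,-1,-1,-1)$ in type $B_2$, and from a transvection in type $C_3$. Its eigenspaces on $V$ then have codimension at least $4,4,3,3,4$ respectively. These cases do not occur.

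\emph{The representation $\Sym^2$ of $A_2$.} Here $\Ad\gamma$ is inner and $c\le5$, so $\gamma=\lambda\Sym^2\gamma'$ for a scalar $\lambda$ and a pseudo-reflection $\gamma'$. If $\gamma'$ is a transvection, then $\gamma-1$ has rank at least three. If $\gamma'=\diag(d,1,1)$, then $\gamma$ has eigenvalues $\lambda d^2,\lambda d,\lambda$ with multiplicities $1,2,3$. This forces $\lambda=1$ and $d=-1$, which is (4).
\end{proof}

\end{document}
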